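# Generic regularity of isoperimetric regions up to dimension eleven

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed manifold of dimension at most 11, we prove that isoperimetric regions of a given volume have smooth, strictly stable boundary for an open dense set of metrics. This was known up to dimension 8. Generic smoothness holds within every conformal class, and a generic metric has only smooth isoperimetric regions outside a closed null set of volumes. In dimension $n+1\ge12$, the singular set generically has dimension less than $n-10$. In every dimension, the quadratic quantitative isoperimetric inequality holds for a dense set of metrics.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n+1\ge8$. An *isoperimetric region* minimizes perimeter among sets of its volume. Its boundary is a constant mean curvature (CMC) hypersurface outside a singular set of dimension at most $n-7$ [GMT, Mor]. Singularities occur for suitable metrics on every such $M$, even with non-zero mean curvature [N1, MN1, MN2]. The basic question is whether they disappear for generic metrics.

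**Previous results.** Marshall-Stevens, Niu and Parise [MNP] proved generic smoothness and nondegeneracy in dimension 8, where singularities are isolated. Higher dimensions are recorded as open in [N2], which proves generic uniqueness in all dimensions. A generic quadratic isoperimetric inequality is known in dimensions at most 7 by Chodosh, Engelstein and Spolaor [CES], and in dimension 8 by [MNP].

For area minimizers without a volume constraint, generic smoothness is known in dimension 8 [HS, Sma], in dimensions 9 and 10 [CMS], and in dimension 11 [CMSW]. Those proofs use ordered families of minimizers. The cut-and-paste argument that produces such families does not preserve volume.

**New results.** Let $\varepsilon>0$ be the absolute constant defined in §2, and put
$$d=\max\{0,\;n-10-\varepsilon\}.$$
Call a region $E$ *good* if $\mathcal H^d(\operatorname{Sing}\partial E)=0$. For $n+1\le11$, good means smooth. Spaces of metrics carry the $C^\infty$ topology.

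**Theorem 1.** *Let $\mathcal G$ be the space of smooth metrics on $M$, or any conformal class.*

*(a) Fix $v>0$. Among the $g\in\mathcal G$ with $\operatorname{Vol}_g(M)>v$, those for which every isoperimetric region of volume $v$ is good form a residual set. If $n+1\le11$, this set is open and dense.*

*(b) For a residual set of $g\in\mathcal G$ and almost every $v\in(0,\operatorname{Vol}_g(M))$, every isoperimetric region of volume $v$ is good. If $n+1\le11$, the exceptional volumes form a relatively closed null set.*

Part (a) reaches the range known for area minimizers. Generic smoothness in dimensions 12 and higher is open for area minimizers, and we do not prove it here.

**Theorem 2.** *Fix $v>0$. In every dimension, for a dense set of metrics $g$ with $\operatorname{Vol}_g(M)>v$, there are an isoperimetric region $E$ of volume $v$ and $c>0$ such that*
$$P_g(G)-P_g(E)\ge c\operatorname{Vol}_g(G\Delta E)^2\qquad\text{whenever }\operatorname{Vol}_g(G)=v.$$
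*If $n+1\le 11$, then for an open dense set of these metrics $g$ with $\operatorname{Vol}_g(M)>v$, every isoperimetric region of volume $v$ is smooth and strictly stable under volume-preserving variations.*

Two ingredients are of independent interest. The analysis in [MN2] uses that a CMC hypersurface minimizes $P-H\operatorname{Vol}$ near an isolated singularity whose cone is strictly stable and strictly minimizing. For isoperimetric regions, no hypothesis on the singularities is needed.

**Theorem 3.** *Let $E$ be an isoperimetric region with mean curvature $H$. There is a neighbourhood $U$ of $\operatorname{Sing}\partial E$ such that, whenever $G\Delta E\subset U$,*
$$P(G)-H|G|\ \ge\ P(E)-H|E|+|G\Delta E|^2.$$

**Theorem 4.** *Let $\{E_t\}_{t\in J}$, $J\subset\mathbb R$, be almost minimizers (§2) with a common constant in a Riemannian $(n+1)$-manifold, not necessarily complete. Suppose that $\partial E_t$ has constant mean curvature $t$, and that $E_t\subset E_{t'}$ for $t<t'$. Then $E_t$ is good for almost every $t\in J$.*

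**Method and credit.** In §3 we show that a penalty supported away from the singular set makes $P-H\operatorname{Vol}$ quadratically coercive. This uses a selection argument in the spirit of [CL] and a new non-concentration lemma for volume. In §4 a change of variables, like Minty's for monotone maps, shows that a finite-dimensional family of isoperimetric regions is a Lipschitz image of a union of nested CMC families. These two steps overcome the volume constraint.

Theorem 4, proved in §§5–6, is a CMC version of the foliation theorem of [CMSW]. The combination of cone splitting with Simon's decay estimate [Si3] comes from [CMS]. The fast/slow dichotomy and the use of cubic Jacobi fields come from [CMSW]. Those papers treat area minimizers, so we give a full proof.

## 2. Preliminaries

Sets have finite perimeter and are identified up to null sets. The boundary $\partial E$ is the support of the perimeter measure. Small balls have positive mean curvature. Two sets are *nested* if one contains the other.

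Fix a metric $g$, with volume $|\cdot|$, and write $d_E=\operatorname{dist}(\cdot,\partial E)$. For smooth $\varphi$ with $\|\varphi\|_{C^5}\le1$, put $g_\varphi=e^{2\varphi/n}g$. Its perimeter is $P_\varphi(E)=\int_{\partial^*E}e^\varphi$, and its volume is denoted $\operatorname{Vol}_\varphi$. Constants are uniform over these metrics.

A set $E$ is an *almost minimizer* if $P(E)\le P(G)+A|E\Delta G|$ for all compactly supported modifications $G$. In a family of almost minimizers, $A$ is fixed. We use three standard groups of facts.

**(F1)** (See [Mag, Mor].) Almost minimizers satisfy uniform density bounds and the monotonicity formula, and have bounded generalized mean curvature. The regular set is locally $C^{1,\alpha}\cap W^{2,p}$, and the singular set has dimension at most $n-7$. A point where the boundary is touched from one side by a $C^2$ hypersurface is regular.

Families of almost minimizers are precompact, and their blow-ups are perimeter minimizers in $\mathbb R^{n+1}$. Convergence holds in $L^1$, as varifolds, and locally in Hausdorff distance. Near regular points of the limit it is graphical and $C^{1,\alpha}$, and it is $C^2$ for CMC boundaries. Hence the Hausdorff content $\mathcal H^d_\infty(\operatorname{Sing}\partial E)$ is upper semicontinuous on $M$.

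The isoperimetric profile is locally Lipschitz. Isoperimetric regions whose volumes stay away from $0$ and the total volume form a family of almost minimizers, and their limits are isoperimetric.

**(F2)** ([BG, Si1].) If $F$ minimizes perimeter in $\mathbb R^{n+1}$, then $\operatorname{Reg}\partial F$ is connected. Every nonnegative superharmonic function on it is locally integrable on $\partial F$. Two nested minimizers whose boundaries meet are equal.

**(F3)** Write a nonflat minimizing cone as $\mathbf C=\mathbf C_0^m\times\mathbb R^k$ with $k$ maximal. The factor $\mathbb R^k$ is its *spine*, and $m\ge7$. Let $\mu$ be the bottom of the Dirichlet spectrum of $-(\Delta+|A|^2)$ on the regular part of the link of $\mathbf C_0$. Stability gives $\mu\ge-(m-2)^2/4$. By [Zhu], $\mu\le-(m-1)$, with equality only for products of two spheres. Put
$$\gamma(\mathbf C)=\tfrac{m-2}2-\sqrt{\tfrac{(m-2)^2}4+\mu}.$$
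Thus $\gamma\ge2$ if $m=7$, $\gamma\ge3-\sqrt2$ if $m=8$, and always $\gamma>1$.

Let $\mathcal C$ be the set of minimizing cones with $m=7$ and $\gamma=2$. Their cross-sections have links $S^3\times S^3$ or $S^2\times S^4$, since the cone over $S^1\times S^5$ is not minimizing [Sim]. The other cones with $m=7$ have $\gamma\ge2+\varepsilon_1$ for an absolute $\varepsilon_1>0$ (see [CMSW]). Indeed, their links are smoothly precompact, and the two product links are isolated modulo rotations because all their Jacobi fields are rotational.

Set $\varepsilon=\frac12\min\{\varepsilon_1,\frac14\}$. Then
$$k<d+1+\gamma(\mathbf C)\quad\text{for }\mathbf C\notin\mathcal C,\qquad\qquad n-7<d+3+\tfrac14. \tag{1}$$

### The gap between nested boundaries

For a CMC almost minimizer $E$, let $r_E(z)$ be the supremum of the $r$ such that $\partial E\cap B_r(z)$ is regular with $|A|\le1/r$. This regularity scale is 1-Lipschitz and continuous under the convergence in (F1).

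By compactness there is $c_0(n)\in(0,\frac14)$ such that, for $x\in\partial E$ and small $r$, some $z\in\partial E\cap B_{r/2}(x)$ has $r_E(z)\ge2c_0r$. Define
$$\mathcal R_E(x,r)=\{z\in\partial E:\operatorname{dist}(z,x)\le r,\ r_E(z)\ge c_0r\}.$$
Define $\mathcal R^\circ_E(x,r)$ with strict inequalities; it has area at least $cr^n$. For a second set $G$, put
$$\omega_{E,G}(x,r)=\min\{\operatorname{dist}(z,\partial G):z\in\mathcal R_E(x,r)\}.$$
We consider nested almost minimizers $E,G$, with $E$ of constant mean curvature $H_E$, such that
$$|H_G-H_E|\le L\,d_E+\mu\quad\text{a.e. on }\partial G. \tag{2}$$
Write $\mathcal L=\Delta+|A|^2$ for the Euclidean Jacobi operator.

**Lemma 5.** *Let $E_j,G_j$ satisfy (2) with constants $L,\mu_j$, and write $\omega_j=\omega_{E_j,G_j}$. Let $x_j\in\partial E_j$, $r_j\to0$ and $\lambda_j>0$. Suppose that, for a fixed $\theta>0$,*
$$\omega_j(x_j,\theta r_j)\le\lambda_j,\qquad\lambda_j/r_j\to0,\qquad\mu_jr_j^2/\lambda_j\to\kappa<\infty.$$
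*Rescale by $r_j^{-1}$ about $x_j$. Along a subsequence, $E_j$ and $G_j$ converge to the same minimizer $F$, and the functions $\operatorname{dist}(\cdot,\partial G_j)/\lambda_j$ on $\partial E_j$ converge locally uniformly on $\operatorname{Reg}\partial F$ to some $u\ge0$.*

*If $\kappa=0$, then $\mathcal Lu=0$. If both boundaries are CMC and the mean curvature of the larger set exceeds that of the smaller by $\mu_j$, then $\mathcal Lu=-\kappa$. If $y_j\in\partial E_j$ converge after rescaling to $y$, and $s>0$, then*
$$\min_{\mathcal R_F(y,s)}u\le\liminf\frac{\omega_j(y_j,sr_j)}{\lambda_j}\le\limsup\frac{\omega_j(y_j,sr_j)}{\lambda_j}\le\inf_{\mathcal R^\circ_F(y,s)}u. \tag{3}$$

*Proof.* The two limits are nested and their boundaries meet, so they agree by (F2). Over compact subsets of $\operatorname{Reg}\partial F$, both rescaled boundaries are graphs. Their difference $w_j\ge0$ solves a linear elliptic equation in divergence form. The coefficients converge to those of $\mathcal L$, and the right side is bounded by $C(Lr_j^2w_j+\mu_jr_j)$.

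The function $r_jw_j/\lambda_j$ is bounded at some point of a fixed compact regular set. Harnack's inequality, connectedness and $C^{1,\alpha}$ estimates give its convergence and the limit equation. Continuity of the regularity scale gives (3). ∎

## 3. Coercivity modulo the regular part

Fix an isoperimetric region $E_0$ of $(M,g)$, with boundary $\Sigma_0$. We first show that the volume between nested boundaries cannot concentrate at the singular set.

**Lemma 6.** *Given $A$ and $L$, there are $\delta>0$ and a neighbourhood $U$ of $\operatorname{Sing}\Sigma_0$ with the following property. Let $E,G$ be nested almost minimizers for $g_\varphi$ that satisfy (2) with $\mu=L|G\Delta E|$. If $\|\varphi\|_{C^5}$, $|E\Delta E_0|$ and $|G\Delta E_0|$ are at most $\delta$, then*
$$|(G\Delta E)\cap U|\le\tfrac12|G\Delta E|.$$

*Proof.* Put $N=G\Delta E$ and $m=|N|$, and assume $m>0$. Define
$$b(x,r)=r^n\big(\omega_{E,G}(x,r)+mr\big).$$

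We use the following covering twice. Let $F$ be $E_0$ or a Euclidean minimizer, let $S\subset\operatorname{Sing}\partial F$ be compact, and let $u\ge0$ be locally integrable on $\partial F$. Take a maximal $s/2$-separated set $\{y_i\}\subset S$. The balls $B_s(y_i)$ have bounded overlap, and they cover $B_{s/4}(S)$ even after their centres are moved slightly. Since $\mathcal H^n(S)=0$,
$$\sum_is^n\Big(1+\inf_{\mathcal R_F^\circ(y_i,s)}u\Big)\le C\int_{\partial F\cap B_s(S)}(1+u)\longrightarrow0\qquad(s\to0). \tag{4}$$

*Step 1.* We claim that there is $K$ such that, for $x\in\partial E$ and $r\le1/K$, there are finitely many balls $B_{r_i}(x_i)$, with $x_i\in\partial E$ and $r_i\le r/2$, satisfying
$$\sum_ib(x_i,r_i)\le\tfrac12b(x,r),\qquad\Big|N\cap B_r(x)\setminus\bigcup_iB_{r_i}(x_i)\Big|\le Kb(x,r).$$

Suppose this fails for $K=j$, at $(x_j,r_j)$. Put $\lambda_j=r_j^{-n}b(x_j,r_j)$. Failure for the empty family gives $\lambda_j/r_j\to0$. Also $\mu_jr_j^2/\lambda_j\le Lr_j\to0$. Lemma 5 gives a Jacobi field $u\ge0$ on a limit $\partial F$, and $u$ is locally integrable by (F2).

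Apply the covering to $S=\operatorname{Sing}\partial F\cap\bar B_1$, and move the centres onto the rescaled $\partial E_j$. By (3) and (4), for a fixed small $s$ the first inequality holds for large $j$. The rest of $N_j\cap B_{r_j}(x_j)$ lies between two graphs over a compact regular set, so its volume is at most $C_sr_j^n\lambda_j$. This is a contradiction for large $j$.

Now iterate the claim. Since $b(x,r)\ge mr^{n+1}$, the total volume of the remaining balls tends to zero. Therefore
$$|N\cap B_r(x)|\le2Kb(x,r)\qquad(x\in\partial E,\ r\le1/K). \tag{5}$$

*Step 2.* Suppose the lemma fails for $\delta=1/j$ and $U=B_{1/j}(\operatorname{Sing}\Sigma_0)$. Over compact subsets of $\operatorname{Reg}\Sigma_0$, the difference $w_j\ge0$ of the two graphs has integral at most $(1+o(1))m_j$. It solves an elliptic equation with right side $O(w_j+m_j)$. So a subsequence of $w_j/m_j$ converges locally uniformly to some $u\ge0$ with $\int_{\Sigma_0}u\le1$.

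The inequalities (3) hold here with $r_j=1$ and $\lambda_j=m_j$. Apply (4) to $S=\operatorname{Sing}\Sigma_0$, and (5) to each ball. For a fixed small $s$ and large $j$, we obtain $|N_j\cap B_{s/4}(S)|<m_j/2$, a contradiction. ∎

Call $(\varphi,E)$ *$\delta$-admissible* if $E$ is isoperimetric for $g_\varphi$, $\|\varphi\|_{C^5}\le\delta$ and $|E\Delta E_0|\le\delta$. If $H$ is the mean curvature of $E$, put
$$D_E(G)=P_\varphi(G)-P_\varphi(E)-H\big(\operatorname{Vol}_\varphi G-\operatorname{Vol}_\varphi E\big).$$

**Lemma 7.** *There are $\delta,C_0>0$ such that $D_E(G)\ge-C_0|G\Delta E|^2$ for every $\delta$-admissible pair and every $G$.*

*Proof.* Work in $g_\varphi$, and put $m=|G\Delta E|$. Almost minimality gives $D_E(G)\ge-Cm$. So we may assume that $m$ is small and $D_E(G)<0$. Then $P(G)\le P(E)+Cm$.

Fix a small ball around a regular point of $\Sigma_0$. In it choose a compactly supported vector field $X$ with $\int_{E_0}\operatorname{div}X\ne0$, and a cutoff $0\le\zeta\le1$ equal to 1 on $\operatorname{spt}X$. Extend $\nu_E$ to a unit field $N$ on the ball with a uniform $C^1$ bound.

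Compare $E$ with the set that equals $E$ on $\{\zeta>\tau\}$ and $G$ on $\{\zeta<\tau\}$. Integrating over $\tau\in(0,1)$ and using the coarea formula gives
$$\int_{\partial E}(1-\zeta)\le\int_{\partial^*G}(1-\zeta)+Cm.$$
Combine this with $P(G)\le P(E)+Cm$ and the divergence theorem:
$$\int_{\partial^*G}\zeta\le\int_{\partial E}\zeta+Cm\le\int_{\partial^*G}\zeta\langle N,\nu_G\rangle+Cm.$$
Thus $\int_{\partial^*G}\zeta|\nu_G-N|^2\le Cm$.

The first variation of $D_E$ at $G$ along $X$ is $\int_{\partial^*G}q(x,\nu_G)$, where
$$q(x,\nu)=\operatorname{div}X-\langle\nabla_\nu X,\nu\rangle-H\langle X,\nu\rangle.$$
Extend $q$ to be 1-homogeneous in $\nu$, and put $Y=\partial_\nu q(x,N)$. For unit $\nu$ we have $q=\langle Y,\nu\rangle+O(\zeta|\nu-N|^2)$. The first variation vanishes at $E$, so by the divergence theorem it is $O(m)$ at $G$.

Flow $G$ along $X$ for a time $O(m)$ to obtain $G'$ with the volume of $E$. Then $0\le D_E(G')\le D_E(G)+Cm^2$. ∎

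**Proposition 8.** *There are $\Lambda\ge1$, $\delta>0$ and a smooth $\chi:M\to[0,1]$ vanishing near $\operatorname{Sing}\Sigma_0$ such that*
$$D_E(G)+\Lambda\int_{G\Delta E}\chi\,d_E\ \ge\ |G\Delta E|^2 \tag{6}$$
*for every $\delta$-admissible $(\varphi,E)$ and every $G$ with $|G\Delta E|\le2\delta$.*

*Proof.* We have $D_E(G\cup E)+D_E(G\cap E)\le D_E(G)$. So it suffices to prove (6) for nested $G,E$, with right side $2|G\Delta E|^2$. We treat $G\supset E$; the other case is symmetric.

The density bounds give $|\{d_E<t\}|\le Ct$. Hence $\int_Nd_E\ge c_1|N|^2$ for every measurable $N$. Fix $\Lambda\ge1$ with $c_1\Lambda/4>8+C_0$. We choose $\chi$ last, and no constant below depends on it.

Suppose the inequality fails for some $G^0\supset E$, and put $m_0=|G^0\setminus E|\in(0,2\delta]$. Let $G$ minimize
$$D_E(G)+\Lambda\int_{G\setminus E}\chi\,d_E+K\big(|G\setminus E|-m_0\big)^2$$
among sets containing $E$, and put $m=|G\setminus E|$. By Lemma 7,
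$$\Lambda\int_{G\setminus E}\chi\,d_E+K(m-m_0)^2\le2m_0^2+C_0m^2.$$
Fix $K$, depending only on $C_0$, so large that this forces $m_0/2\le m\le2m_0$. Then
$$\Lambda\int_{G\setminus E}\chi\,d_E\le(8+C_0)m^2. \tag{7}$$

The set $G$ is an almost minimizer with a uniform constant. Indeed, for any $G'$ the set $G'\cup E$ is a competitor, and
$$P_\varphi(G'\cup E)\le P_\varphi(G')+P_\varphi(E)-P_\varphi(G'\cap E)\le P_\varphi(G')+C|G\Delta G'|.$$
Away from $\partial E$, the Euler–Lagrange equation gives $|H_G-H|\le L(d_E+m)$ with a uniform $L$. On $\partial G\cap\partial E$ we have $H_G=H$ almost everywhere, because two $W^{2,p}$ functions have equal second derivatives almost everywhere on their coincidence set.

So for small $\delta$, Lemma 6 applies with a neighbourhood $U$ independent of $\chi$. Choose $\chi=1$ outside $U$. Then $\int_{G\setminus E}\chi\,d_E\ge c_1m^2/4$, contradicting (7). ∎

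Theorem 3 follows by taking $\varphi=0$, $E=E_0$, and a neighbourhood of the singular set of small volume on which $\chi=0$.

## 4. Proofs of Theorems 1 and 2, assuming Theorem 4

Keep $E_0,\Lambda,\chi$ as above. Choose compact smooth domains $K\subset\operatorname{int}K'$ in $\operatorname{Reg}\Sigma_0$. Choose $\xi\in C_c^\infty(\operatorname{int}K)$ with $0\le\xi\le1$ and $\xi=1$ near $\Sigma_0\cap\operatorname{spt}\chi$.

Use Fermi coordinates $(x,s)$ on a thin tube over $K'$, in which $E_0=\{s<0\}$. Let $\vartheta(s)$ be a cutoff for the tube that equals 1 near $0$. For $a\in C^\infty(K)$, put
$$\psi_a(x,s)=-\xi(x)\,a(x)\,s\,\vartheta(s),$$
extended by zero to $M$.

**Proposition 9.** *There are a finite-dimensional space $V\subset C^\infty(K)$ and $\delta>0$ such that, for every $\varphi_0\in C^\infty(M)$, the following subset of $V\times\mathbb R$ is $\sigma$-compact and null:*
$$\big\{(a,\operatorname{Vol}_{\varphi_0+\psi_a}E):\ (\varphi_0+\psi_a,E)\text{ is $\delta$-admissible and $E$ is not good}\big\}.$$

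*Proof.* For now let $V$ be any finite-dimensional subspace, with the supremum norm. We write $o(1)$ for quantities that tend to zero uniformly as $\delta\to0$ with $V$ fixed.

Consider an admissible pair $(\varphi,E)$ with $\varphi=\varphi_0+\psi_a$ and mean curvature $H$. In the tube, $\partial E$ is a graph $s=u(x)$ with $\|u\|_{C^2}=o(1)$. Put
$$z=H+\xi\,(a+\Lambda u)$$
in the tube, and $z=H$ elsewhere. Take a second such pair, marked by primes, and put
$$w=u'-u,\qquad\Delta_0=|H-H'|+\|a-a'\|,\qquad W=E\setminus E'.$$

*Step 1: comparison.* We claim that
$$2|W|^2\le\int_W\big(z-z'+o(1)\Delta_0\big). \tag{8}$$
Apply (6) to $E$ with competitor $E\cap E'$, and to $E'$ with competitor $E\cup E'$. Both symmetric differences equal $W$, so
$$2|W|^2\le D_E(E\cap E')+D_{E'}(E\cup E')+\Lambda\int_W\chi\,(d_E+d_{E'}).$$
The set $W$ lies within distance $o(1)$ of $\Sigma_0$. Following the $s$-lines gives $\chi(d_E+d_{E'})\le\xi(u-u')$ on $W$.

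By submodularity of $P_\varphi$, the two $D$-terms sum to at most
$$(P_{\varphi'}-P_\varphi)(E\cup E')-(P_{\varphi'}-P_\varphi)(E')+H\operatorname{Vol}_\varphi W-H'\operatorname{Vol}_{\varphi'}W.$$
Since $\psi_{a'-a}$ vanishes on $\Sigma_0$, the volume terms equal $\int_W(H-H'+o(1)\Delta_0)$.

For the perimeter terms, put $h=e^{\varphi'}-e^\varphi$, which is supported in the tube. The graphs of $u'+\tau(u-u')$, $0<\tau<1$, foliate the part of $W$ in the tube. Let $\nu$ and $H_g$ be their normals and mean curvatures in $g$. Integrating the first variation formula in $\tau$ shows that the perimeter terms equal
$$\int_W(\partial_\nu h+hH_g)=\int_W\big(\xi(a-a')+o(1)\Delta_0\big).$$
There is no boundary term, because the variation is the Lipschitz function $(u-u')_+$. This proves (8).

By (8) and its counterpart with the two pairs exchanged,
$$|E\Delta E'|\le\|z-z'\|_\infty+o(1)\Delta_0. \tag{9}$$

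The graph of $u$ solves $H_g+\partial_\nu\varphi=He^{\varphi/n}$. Subtract this from the equation for $u'$. The result is a linear elliptic equation for $w$ with right side
$$H'-H+\xi(a'-a)+o(1)\Delta_0=z'-z-\Lambda\xi w+o(1)\Delta_0.$$
Move $\Lambda\xi w$ to the left. Interior estimates and (9) give
$$\|w\|_{C^1(K)}\le C_1\|z-z'\|_\infty+o(1)\Delta_0, \tag{10}$$
with $C_1$ independent of $V$.

*Step 2: change of variables.* Interpolation with a fine partition of unity gives a finite-rank linear map $\Pi:C^1(K)\to C^\infty(K)$ with
$$\|\Pi w\|_\infty\le\|w\|_\infty,\qquad\|w-\Pi w\|_\infty\le(4\Lambda C_1)^{-1}\|w\|_{C^1(K)}.$$
Take $V$ to be its range. Define
$$q=a+\Lambda\Pi u\in V,\qquad\Delta_1=|H-H'|+\|q-q'\|.$$
Then
$$z'-z=H'-H+\xi(q'-q)+\Lambda\xi(w-\Pi w),\qquad\Delta_0\le\Delta_1+\Lambda\|w\|_{C^1(K)}.$$
Insert these into (10) and absorb. For small $\delta$ we obtain $\|w\|_{C^1(K)}\le2C_1\Delta_1$, and therefore
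$$\Delta_0+|E\Delta E'|\le C\Delta_1.$$
Thus $(q,H)$ determines $(a,E)$, and the map $(q,H)\mapsto(a,\operatorname{Vol}_\varphi E)$ is Lipschitz on its domain.

If moreover $q=q'$ and $H<H'$, then
$$z-z'+o(1)\Delta_0\le-\Delta_1+\tfrac12\Delta_1+o(1)\Delta_1<0.$$
By (8), $E\subset E'$.

*Step 3: Fubini.* For fixed $q$, the regions therefore form an increasing family indexed by their mean curvature. Outside a compact subset of the tube all their metrics equal $g_{\varphi_0}$, and inside the tube they have no singularities. By Theorem 4, they are good for almost every $H$.

By (F1), the admissible $(a,E)$ with $\|a\|\le i$ and $\mathcal H^d_\infty(\operatorname{Sing}\partial E)\ge1/i$ form a compact set for each integer $i\geq 1$. So the values $(q,H)$ of regions that are not good form a $\sigma$-compact set. It is null by Fubini's theorem. Its image under the Lipschitz map of Step 2 is also $\sigma$-compact and null, since source and target are both $V\times\mathbb R$. ∎

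**Proof of Theorem 1.** Fix $g$ and a compact interval $I\subset(0,|M|)$. The isoperimetric regions with volume in $I$ form an $L^1$-compact set. Cover it by finitely many balls of radii $\delta_i/2$ about regions $E_i$, where $\delta_i,V_i$ come from Proposition 9. For $a=(a_i)\in\bigoplus V_i$, put $\psi_a=\sum\psi_{a_i}$.

For small $a$, every isoperimetric region of $g_{\psi_a}$ with volume in $I$ is $\delta_i$-admissible relative to some $E_i$. Apply Proposition 9 in the variable $a_i$, with the other components absorbed in $\varphi_0$, and use Fubini's theorem. We conclude:

> $(\ast)$ For almost every $(a,v)$ with $a$ small and $v\in I$, all isoperimetric regions of $g_{\psi_a}$ of volume $v$ are good.

Let $B_i(g)$ be the set of volume fractions in $[1/i,1-1/i]$ at which some isoperimetric region has $\mathcal H^d_\infty(\operatorname{Sing})\ge1/i$. By (F1), the set $\{(g,s):s\in B_i(g)\}$ is closed. So each of the conditions
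$$v/\operatorname{Vol}_g(M)\notin B_i(g),\qquad\qquad\mathcal H^1(B_i(g))<1/i$$
is open.

The second condition is dense in $\mathcal G$ by $(\ast)$. For the first, choose $(a_j,v_j)\to(0,v)$ as in $(\ast)$, and rescale $g_{\psi_{a_j}}$ by a constant to turn $v_j$ into $v$. This shows that it is dense too. Intersecting over $i$ proves the residual statements.

When $d=0$, goodness is smoothness. By (F1), the condition that all isoperimetric regions are smooth is open in $(g,v)$. This gives the remaining assertions. ∎

**Proof of Theorem 2.** By [N2, Theorem 2], the isoperimetric region of volume $v$ is unique for a residual set of metrics. Start with such a metric and its region $E=E_0$. For small $\tau>0$, put $\varphi=\tau\,\xi(x)s^2\vartheta(s)$.

Let $G$ be an almost minimizer for $g_\varphi$ that is close to $E$ and has $\operatorname{Vol}_\varphi G=\operatorname{Vol}_\varphi E$. In the tube, $\partial G$ is the graph of a $C^1$-small function $w$. With $Y=\int\xi w^2$, we have
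$$P_\varphi(G)-P(G)\ge\tfrac\tau2Y,\qquad\int_{G\Delta E}\chi\,d_E\le Y,\qquad\big||G|-|E|\big|\le C\tau\|w\|_\infty Y.$$
For large $C$, the quantity $P(G)-P(E)+C\big||G|-|E|\big|$ is nonnegative, since the profile is Lipschitz. By (6) it is also at least $|G\Delta E|^2-\Lambda Y$. It is therefore at least $\frac{\tau}{4\Lambda}(|G\Delta E|^2-\Lambda Y)$. Since $P_\varphi(E)=P(E)$, it follows that
$$P_\varphi(G)-P_\varphi(E)\ge\frac\tau{4\Lambda}|G\Delta E|^2. \tag{11}$$
The closeness required of $G$ is independent of $\tau$. Hence, for small $\tau$, $E$ is the unique $g_\varphi$-isoperimetric region of its volume. Fix such a $\tau$.

Suppose there are sets $G_i$ of that volume with $P_\varphi(G_i)-P_\varphi(E)<m_i^2/i$, where $m_i=|G_i\Delta E|$. Uniqueness gives $m_i\to0$. Following [CL], let $G_i'$ minimize $P_\varphi(G)+(|G\Delta E|-m_i)^2$ at that volume. These sets are uniform almost minimizers, by the usual volume-fixing variations. They satisfy $|G_i'\Delta E|/m_i\to1$ and $P_\varphi(G_i')-P_\varphi(E)<m_i^2/i$, contradicting (11). A constant rescaling restores the volume $v$ and proves the first assertion.

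If $n+1\le11$, intersect this dense set with the open dense set of Theorem 1(a). For a smooth region, the quadratic inequality makes the second variation positive on every nonzero function of mean zero. Finally, the property that all isoperimetric regions of volume $v$ are smooth and strictly stable is open, by (F1). ∎

## 5. Nested CMC families

We turn to Theorem 4. Fix a compact subset of the manifold. Let $\mathcal S$ be the set of pairs $p=(x_p,t_p)$ such that $x_p$ lies in this subset and in $\operatorname{Sing}\partial E_{t_p}$. Distances between such pairs refer to the points $x_p$. Write
$$\hat\omega(p,t',r)=r^{-1}\omega_{E_{t_p},E_{t'}}(x_p,r).$$

There is $c>0$ such that
$$\hat\omega(p,t',r)\ge c\,|t_p-t'|\,r\qquad(r\le c). \tag{12}$$
Otherwise Lemma 5, with $\lambda_j=|t_{p_j}-t_j'|r_j^2$, gives $u\ge0$ with $\mathcal Lu=-1$ that vanishes at a regular point. This is impossible.

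**Lemma 10.** *Let $\mathbf C$ be a nonflat minimizing cone, and let $0<\gamma<\gamma(\mathbf C)$. Suppose that $u\ge0$ solves $\mathcal Lu=-\kappa$ on $\operatorname{Reg}\mathbf C$, where $\kappa\ge0$ is constant. Then $\kappa=0$. Moreover, for compact $K\subset\operatorname{Reg}\mathbf C$ and $R\ge1$,*
$$\sup_{RK}u\le C(\mathbf C,K,\gamma)\,R^{-\gamma}\inf_Ku.$$

*Proof.* Use coordinates $(\rho\vartheta,y)$ on $\mathbf C_0^m\times\mathbb R^k$. Choose a compact smooth domain $D$ in the regular part of the link whose first Dirichlet eigenvalue gives, by the formula in (F3), an exponent $\gamma_D>\gamma$. Let $\phi\ge0$ be the eigenfunction. By Green's formula,
$$h(\rho,y)=\rho^{\gamma_D}\int_Du(\rho\vartheta,y)\phi(\vartheta)\,d\vartheta$$
satisfies $h_{\rho\rho}+\beta\rho^{-1}h_\rho+\Delta_yh\le0$, where $\beta=m-1-2\gamma_D\ge1$.

On $\{0<\rho\le R,\ |y|\le R\}$, the function $1+(n\rho^2-2|y|^2)/R^2$ is a subsolution bounded above by $n+1$. At boundary points with $\rho>0$, it is positive only within $\Gamma_R=\{R/\sqrt n\le\rho\le R,\ |y|\le R\}$. Compare a multiple of it with the supersolution $h+\tau\log(R/\rho)$, and let $\tau\downarrow0$. This gives $\inf_{\Gamma_R}h\le(n+1)h(1,0)$.

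So for a fixed compact $K_0\subset\operatorname{Reg}\mathbf C$,
$$\inf_{RK_0}u\le CR^{-\gamma}\sup_{K_0}u.$$
On the other hand, $u\ge0$ and $\Delta u\le-\kappa$ imply $u\ge c\kappa R^2$ on $RK_0$. Hence $\kappa=0$. Harnack's inequality at scales $1$ and $R$ finishes the proof. ∎

Let $\Theta(p,r)=e^{Cr}r^{-n}\mathcal H^n(\partial E_{t_p}\cap B_r(x_p))$ be the monotone density ratio. For $Z\subset\mathcal S$, small $\delta$ and $r\le\delta^2$, put
$$Z(\delta,r)=\{p\in Z:\Theta(p,r/\delta)-\Theta(p,0+)\le\delta\}.$$
For fixed $\delta$, these sets increase to $Z$ as $r\downarrow0$.

A *conical sequence* in $Z$ is a sequence $p_j\in Z(\delta_j,r_j)$ with $\delta_j\to0$. After rescaling by $r_j^{-1}$ about $x_{p_j}$ and passing to a subsequence, $E_{t_{p_j}}$ converges to a set $F$ bounded by a nonflat minimizing cone $\mathbf C$.

A *neighbour sequence* consists of points $p_j'\in Z(\delta_j,r_j)$ within distance $r_j$ of $p_j$, along a subsequence, whose rescaled positions converge to some $y$. We call $y$ its limit.

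**Lemma 11.** *For a neighbour sequence, the rescaled sets $E_{t_{p'_j}}$ also converge to $F$, and $y$ lies in the spine of $\mathbf C$.*

*Proof.* Any limit has the form $F'+y$ with $F'$ a cone, and it is nested with $F$. Blowing down and using (F2) gives $F'=F$. By scaling, $F$ and $F+sy$ are nested in the same order for all $s>0$. So the Jacobi field $\langle y,\nu\rangle$ has a sign. It is homogeneous of degree zero, so it vanishes by Lemma 10. ∎

**Lemma 12.** *Let $Z\subset\mathcal S$ and $\sigma\ge0$. Assume the following.*

*(a) There is $C$ such that $\hat\omega(p,t_{p'},r)\le Cr^\sigma$ whenever $\delta\le1/C$ and $p,p'\in Z(\delta,r)$ are within distance $r$.*

*(b) Every conical sequence in $Z$ has a subsequence, with limit cone $\mathbf C$, for which the limits of all neighbour sequences lie in one linear subspace $T$ with $\dim T<d+\sigma+1+\gamma(\mathbf C)$.*

*Then $\mathcal H^d(\{x:(x,t)\in Z\})=0$ for almost every $t$.*

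Condition (a) is automatic when $\sigma=0$.

*Proof.* *Step 1.* We claim that there is $\delta_1>0$ such that, for every $p\in Z(\delta_1,r)$, there are $\theta\in(0,\frac12]$ and $\alpha>0$ with these properties:

1. The points of $Z(\delta_1,r)$ within distance $r$ of $p$ can be split into at most $\frac12\theta^{-(d+\sigma+\alpha)}$ sets of diameter at most $\theta r$.
2. For each such point $p'$ and each $t'\in J$ with $\hat\omega(p',t',\theta r)\le\delta_1$, we have $\hat\omega(p',t',r)\le\theta^\alpha\hat\omega(p',t',\theta r)$.

Otherwise there is a conical sequence of counterexamples. Take $\mathbf C$ and $T$ from (b). Choose $0<\gamma<\gamma(\mathbf C)$ and $0<\alpha<1+\gamma$ with $\dim T<d+\sigma+\alpha$. For fixed small $\theta$, property 1 holds for large $j$, since $C\theta^{-\dim T}$ sets suffice.

Suppose property 2 fails for infinitely many $j$, at $p_j'$ and $t_j'$. Apply Lemma 5 about $x_{p_j'}$, with $\lambda_j=\theta r_j\,\hat\omega(p_j',t_j',\theta r_j)$. Its hypotheses hold along a subsequence by (12), and the limit cone is $\mathbf C$ by Lemma 11. We obtain $u\ge0$ with $\mathcal Lu=-\kappa$ and
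$$\min_{\mathcal R_F(0,\theta)}u\le1,\qquad\inf_{\mathcal R_F^\circ(0,1)}u\ge\theta^{\alpha-1}.$$
Lemma 10 gives $\theta^{\alpha-1}\le C\theta^\gamma$, with $C$ independent of $\theta$. This is false for small $\theta$, which proves the claim.

*Step 2.* By Lemma 11 and (a), there is $\delta_2\le\delta_1$ such that
$$\hat\omega(p,t_{p'},r)\le\min\{\delta_1,Cr^\sigma\} \tag{13}$$
whenever $p,p'\in Z(\delta_2,r)$ are within distance $r$. The set $Z$ is a countable union of sets $Y_0\subset Z(\delta_2,r_0)$ of diameter at most $r_0$, with $r_0$ small enough for (12). Fix one of them.

Split $Y_0$ repeatedly using property 1. Each piece $Y$ receives a radius $r_Y$ and a weight $X_Y$, starting from $(r_0,1)$. The children of $Y$ receive $(\theta r_Y,\theta^\alpha X_Y)$, where $\theta,\alpha$ belong to a chosen point of $Y$ at scale $r_Y$. In generation $i$,
$$\sum_YX_Y\,r_Y^{d+\sigma}\le2^{-i}.$$

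For $p,p'\in Y$, start from (13) and apply property 2 successively to the ancestors of $Y$. With (12), this gives
$$c\,r_0|t_p-t_{p'}|\le\hat\omega(p,t_{p'},r_0)\le CX_Yr_Y^\sigma.$$
So the parameters $t_p$ of $Y$ lie in an interval $I_Y$ of length at most $C'X_Yr_Y^\sigma$. The function $\sum_Yr_Y^d1_{I_Y}$, summed over generation $i$, has integral at most $C'2^{-i}$. It therefore tends to zero almost everywhere, which proves the lemma. ∎

By (1), only cones in $\mathcal C$ can violate (b) when $\sigma=0$ and $T$ is the spine. For $n\le9$ they do not, since $n-7<3$. So Theorem 4 is already proved in dimensions up to 10. The next section treats the general case.

## 6. Cylinders over quadratic cones

Put $k=n-7$. In suitable coordinates $(x',x'',y)\in\mathbb R^{a+1}\times\mathbb R^{b+1}\times\mathbb R^k$, a cone $\mathbf C\in\mathcal C$ is $\{U=V\}$, where
$$U=b|x'|^2,\qquad V=a|x''|^2,\qquad(a,b)\in\{(3,3),(2,4),(4,2)\}.$$
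Let $\rho=|(x',x'')|$. We use the barrier
$$f=f_{\mathbf C}=(U-V)\max\{U,V\}^{2/3}.$$
Functions of this form appear as subcalibrations in [Liu]. The use of barriers for non-concentration follows [Si2, Sz].

The function $f$ is $C^1$, homogeneous of degree $10/3$, and smooth off $\mathbf C$. There
$$|f|\asymp\rho^{7/3}\operatorname{dist}(\cdot,\mathbf C),\qquad|\nabla f|\asymp\rho^{7/3},\qquad|\nabla^2f|\le C\rho^{4/3}.$$
At a point with $U=1$ and $V=\tau\in[0,1)$, direct computation gives
$$|\nabla f|^3\operatorname{div}\frac{\nabla f}{|\nabla f|}=\frac{8ab}{27}(1-\tau)\big[2b(5-2\tau)^2+18a\tau-15(5+2\tau)\big].$$
In the three cases the bracket equals
$$75-96\tau+24\tau^2,\qquad125-154\tau+32\tau^2,\qquad25-38\tau+16\tau^2.$$
Each decreases on $[0,1]$ to the value 3. Exchanging the two factors covers $U<V$. Thus, off $\mathbf C$,
$$\operatorname{div}\big(\nabla|f|/|\nabla f|\big)\ge c\,|f|\rho^{-13/3}. \tag{14}$$

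### Jacobi fields

By translation and rotation fields we mean the normal components on $\mathbf C$ of the corresponding Euclidean Killing fields. For a Jacobi field $v$ on $\operatorname{Reg}\mathbf C$, put
$$[v]_R=R^{-10/3}\sup_{\mathbf C\cap B_R}|\nabla f|\,|v|.$$
For fields homogeneous of degree one, this is independent of $R$.

**Lemma 13.** *If $[v]_R\le CR^{1/4}$ for all $R\ge1$, then $v$ is the sum of a translation field, a rotation field and $\rho^{-2}Q(\rho,y)$. Here $Q$ is a harmonic polynomial on $\mathbb R^3\times\mathbb R^k$ of degree at most 3 that is radial in $\mathbb R^3$.*

*Proof.* On the link $S^a\times S^b$, the eigenvalues of $-(\Delta+|A|^2)$ are
$$6i(i+a-1)/a+6l(l+b-1)/b-6\qquad(i,l\ge0).$$
Write them as $e(e+5)$ with $e\ge-2$. Constants have $e=-2$. The eigenfunctions with $e=0$ and $e=1$ come from translations and rotations of $\mathbb R^8$. All other eigenvalues are at least 9, and so have $e>5/4$.

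Write the coefficient of an eigenfunction in $v$ as $\rho^eh(\rho,y)$. Then
$$h_{\rho\rho}+(6+2e)\rho^{-1}h_\rho+\Delta_yh=0.$$
By hypothesis and interior estimates, $|h|+\rho|\nabla h|\le CR^{7/3+5/4}\rho^{-7/3-e}$ on $B_R$ for $R\ge1$.

For $e\in\{-2,0,1\}$, the function $h$ is harmonic on $(\mathbb R^{7+2e}\setminus\{0\})\times\mathbb R^k$. It is $o(\rho^{-5-2e})$ near the axis, so the axis is removable. By its growth, $h$ is a polynomial of degree at most $1-e$. These modes give the fields listed.

For $e>5/4$, multiply the equation by $h\rho^{6+2e}$ and integrate. The boundary term at the axis is $O(\rho^{1/3})$ and vanishes in the limit. Hence the mean of $h^2$ over $B_R$, with weight $\rho^{6+2e}$, is nondecreasing in $R$. It is also $O(R^{5/2-2e})$, so $h=0$. ∎

In particular, translation and rotation fields have mean zero on each link $\{\rho=\text{const},\ y=\text{const}\}$.

We also use the following description of nearby cones. Suppose that $\mathbf C_j\to\mathbf C$, where each $\mathbf C_j$ is a translate of a cone in $\mathcal C$. Then $\mathbf C_j=\exp(\ell_jX_j)\mathbf C$, where $\ell_j\to0$ and $X_j$ is a unit Killing field in a fixed complement of those tangent to $\mathbf C$. Along a subsequence $X_j\to X$. Over compact regular sets, $\mathbf C_j$ is then the graph of
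$$\ell_j\big(\langle X,\nu\rangle+o(1)\big), \tag{15}$$
and $\langle X,\nu\rangle$ vanishes on no open set, by analyticity. If $\mathbf C_j\in\mathcal C$, we may use rotations only.

### The excess

For $p\in\mathcal S$, let $\Sigma_{p,r}=r^{-1}\exp_{x_p}^{-1}(\partial E_{t_p})$, and define
$$\eta(p,r)=r^{1/2}+\min_{\mathbf C\in\mathcal C}\ \sup_{\Sigma_{p,r}\cap B_1}|f_{\mathbf C}|.$$
This quantity is bounded, and
$$\eta(p,\theta r)\le\theta^{-10/3}\eta(p,r)\qquad(0<\theta\le1). \tag{16}$$

**Lemma 14.** *Let $p_j\in\mathcal S$ and $r_j,\lambda_j\to0$. Suppose that*
$$\Gamma(R):=\limsup_j\eta(p_j,Rr_j)/\lambda_j<\infty\quad\text{for all }R>0.$$
*Pass to a subsequence and choose frames in which the optimal cone at scale $r_j$ is a fixed $\mathbf C$. Then, over compact regular sets, $\Sigma_j=\Sigma_{p_j,r_j}$ is the graph of a function $w_j$, and a subsequence of $w_j/\lambda_j$ converges to a Jacobi field $v$. Moreover:*

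*(a) For each $R>0$ there is a rotation field $W_R$ with $[v-W_R]_R\le\Gamma(R)$.*

*(b) If $v$ is a rotation field, then $\eta(p_j,r_j)-r_j^{1/2}=o(\lambda_j)$.*

*Proof.* The boundaries $\Sigma_j$ converge to $\mathbf C$. On a fixed regular piece, the optimal cones at scales $r_j$ and $Rr_j$ are both within $O(\lambda_j)$ of $\Sigma_j$. By (15), they differ by a rotation of size $O(\lambda_j)$. Since $f$ is locally Lipschitz, $|f_{\mathbf C}|\le C_R\lambda_j$ on $\Sigma_j\cap B_R$.

The mean curvature of $\Sigma_j$ is $O(r_j)$, and the rescaled metric is Euclidean up to $O(r_j^2)$. Both errors are $o(\lambda_j)$, since $\lambda_j\ge cr_j^{1/2}$. Elliptic estimates now give $v$, and passing to the limit in the definition of $\eta$ gives (a).

For (b), rotate by $O(\lambda_j)$ so that $v=0$. Suppose that, along a subsequence, $|f(z_j^0)|\ge\tau\lambda_j$ for a fixed $\tau\in(0,1)$ and points $z_j^0\in\Sigma_j\cap B_1$. Let $y_j^0$ be their spine coordinates. Maximize
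$$\Phi=|f|-4C_3\lambda_j|y-y_j^0|^2$$
over $\Sigma_j\cap\bar B_2$. At a maximum point $z_j$, we have $|f|\ge\tau\lambda_j$ and $|y-y_j^0|\le\frac12$. Since $v=0$, we must have $\rho=\rho(z_j)\to0$. So $z_j$ is an interior point, and it is regular by (F1).

Put $\zeta=\lambda_j\rho^{-7/3}$. From $\tau\lambda_j\le|f|\le C\rho^{10/3}$ we get $\zeta\le C\rho/\tau$. The normal of the level set of $\Phi$ at $z_j$ is tilted from that of $|f|$ by $O(\zeta)$, in spine directions, which $\nabla^2f$ annihilates. By (14), the Euclidean mean curvature of this level set is therefore at least
$$c\tau\zeta\rho^{-2}-C\zeta^2\rho^{-1}-C\zeta\ \ge\ \tfrac c2\tau\lambda_j\rho^{-13/3}$$
for large $j$. Passing to the rescaled metric changes it by $O(r_j^2/\rho)$. But $\Sigma_j$ touches this level set from within $\{\Phi\le\Phi(z_j)\}$ and has mean curvature $O(r_j)$. This contradicts $\lambda_j\ge cr_j^{1/2}$. ∎

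**Lemma 15.** *In Lemma 14, suppose that $\lambda_j=\eta(p_j,r_j)$ and $\Gamma(R)\le K\max\{R^{1/4},R^{-1/2}\}$ for all $R>0$. Then $v=\rho^{-2}Q+W$, where $W$ is a rotation field and $Q$ is a nonzero homogeneous cubic as in Lemma 13. In particular, $\inf_R\Gamma(R)>0$.*

*Proof.* By Lemma 14(a), $[W_{2R}-W_R]_1\le CR^{1/4}$ for $R\ge1$. Summing over dyadic scales gives $[v]_R\le CR^{1/4}$. By Lemma 13, $v$ lies in a finite-dimensional space and is a sum of homogeneous fields $v_i$ of degrees $-2\le i\le1$.

Equivalence of norms on that space, modulo rotation fields, gives $R^{i-1}[v_i]_1\le C\,\Gamma(R)$ for $i\le0$. Letting $R\to0$ shows that these components vanish.

Next, $R^{1/2}\limsup r_j^{1/2}/\lambda_j\le KR^{1/4}$ for all $R\ge1$, so $r_j^{1/2}=o(\lambda_j)$. By Lemma 14(b), $v$ is not a rotation field. Hence $Q\ne0$, and Lemma 14(a) bounds $\Gamma$ from below. ∎

Call $p$ *$K$-fast* if $\eta(p,r)\le Kr^{1/4}$ for $r\le1/K$. Call it *$K$-slow* if
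$$\eta(p,Rr)\le K\max\{R^{1/4},R^{-1/2}\}\,\eta(p,r)\qquad\text{whenever }r,Rr\le1/K.$$

**Lemma 16.** *Every $p\in\mathcal S$ is $K$-fast or $K$-slow for some integer $K$.*

*Proof.* For $\sigma\in\{-\frac12,\frac14\}$, put $\psi_\sigma(r)=r^{-\sigma}\eta(p,r)$. We first show that no sequence $s_j\to0$ satisfies
$$\limsup_j\psi_\sigma(Rs_j)/\psi_\sigma(s_j)\le1\quad\text{for every }R>0. \tag{17}$$
If $\eta(p,s_j)\to0$ along a subsequence, then (17) gives $\Gamma(R)\le R^\sigma$, contradicting Lemma 15. Otherwise, pass to a tangent cone at the scales $s_j$. Then $\eta(p,Rs_j)$ has the same positive limit for every $R$, which also contradicts (17).

Take $\sigma=-\frac12$, so that $\psi_\sigma$ is bounded. If the slow inequality for $R\le1$ fails for every $K$, there are $r_j\to0$ with $\sup_{(0,r_j]}\psi_\sigma\ge j\psi_\sigma(r_j)$. Choose $s_j\le r_j$ attaining this supremum up to a factor $1+1/j$. By (16), $r_j/s_j\to\infty$. So (17) holds, a contradiction.

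Now take $\sigma=\frac14$, and suppose $p$ is not fast for any $K$. Then $\psi_\sigma$ is unbounded near $0$. If the slow inequality for $R\ge1$ fails for every $K$, there are $r_j<r_j'\to0$ with $\psi_\sigma(r_j')\ge j\psi_\sigma(r_j)$. Fix a small $r_*$, and choose $s_j$ maximizing $\psi_\sigma$ on $[r_j,r_*]$ up to a factor $1+1/j$. Then $\psi_\sigma(s_j)\to\infty$, so $s_j\to0$.

For fixed $R$ and large $j$, either $Rs_j\in[r_j,r_*]$ or $Rr_j\le Rs_j<r_j$. In the second case, (16) gives $\psi_\sigma(Rs_j)\le C_R\psi_\sigma(r_j)=o(\psi_\sigma(s_j))$. Again (17) holds, a contradiction. ∎

### Proof of Theorem 4

By Lemma 16, it suffices to verify the hypotheses of Lemma 12 when $Z$ is the set of $K$-fast points or the set of $K$-slow points.

*Comparing two boundaries.* Let $p_j$ be a conical sequence and $p_j'$ a neighbour sequence with limit $y$. Suppose both satisfy the hypotheses of Lemma 14 with the same $\lambda_j$, and let $v,v'$ be the resulting fields. By Lemma 11, both boundaries converge to the same cone $\mathbf C$, and $y$ lies in its spine.

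The two rescaled normal coordinate systems differ by a Euclidean motion, up to an error $O(r_j)=o(\lambda_j)$. So, seen from $p_j$, the optimal cone of $p_j'$ has the form (15).

We claim that $\ell_j=O(\lambda_j)$. Otherwise, along a subsequence, the difference of the graphs of the two boundaries, divided by $\ell_j$, converges to $\langle X,\nu\rangle\not\equiv0$. This limit has a sign because the sets are nested. But it has mean zero on each link, a contradiction.

Hence the difference of the two graphs, divided by $\lambda_j$, subconverges to
$$v'(\cdot-y)-v+\langle X',\nu\rangle \tag{18}$$
for some Killing field $X'$. The function (18) has a sign.

*Fast points.* Take $\sigma=\frac14$ and $\lambda_j=r_j^{1/4}$. By (18), $\hat\omega(p_j,t_{p_j'},r_j)=O(r_j^{1/4})$ along every such pair of sequences. This gives (a), by contradiction. Every limit cone lies in $\mathcal C$, so (b) holds with $T$ the spine, by the second inequality in (1).

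*Slow points.* Take $\sigma=0$, so that (a) is automatic. Consider a conical sequence with limit $\mathbf C$. If $\mathbf C\notin\mathcal C$, then (b) holds with $T$ the spine, by (1).

If $\mathbf C\in\mathcal C$, then $\eta(p_j,r_j)\to0$. Along a subsequence, Lemma 15 gives a nonzero homogeneous cubic $Q$. Put
$$T=\{y\in\mathbb R^k:\partial_yQ\equiv0\}.$$
No nonzero homogeneous cubic on $\mathbb R^3$ is radial. Hence $\dim T\le n-8<d+3$.

Let $p_j'$ be a neighbour sequence with limit $y$. By Lemma 11, $\eta(p_j',r_j)\to0$, so Lemma 15 gives a second nonzero homogeneous cubic $Q'$. Take $\lambda_j=\max\{\eta(p_j,r_j),\eta(p_j',r_j)\}$ in (18), and average over the links. We find that
$$c'Q'(\cdot-y)-cQ$$
has a sign, for some $c,c'\ge0$ with $\max\{c,c'\}=1$.

This function is a harmonic polynomial on $\mathbb R^3\times\mathbb R^k$, so it is constant. Its cubic terms give $c'Q'=cQ\ne0$. Its quadratic terms then give $\partial_yQ\equiv0$. Thus $y\in T$, and (b) holds.

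Lemma 12 now applies to countably many sets that cover $\mathcal S$. Exhausting the manifold by compact sets proves Theorem 4, and completes the proofs of Theorems 1 and 2. ∎
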